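\documentclass[11pt]{article}
\usepackage[a4paper,left=25mm,right=25mm,top=2cm,bottom=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,mathtools,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\dv}{div}
\title{\Large\bf Dimension-free weak-type $(1,1)$ bounds for maximal truncations of rough singular integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\vspace{-3em}
\noindent\textbf{Abstract}. We prove that the maximal truncation of every homogeneous singular integral on $\R^d$ with angular part $\Omega\in L\log L(S^{d-1})$ has weak-type $(1,1)$ norm at most $C\|\Omega\|_{L\log L}$, where $C$ is absolute and the sphere carries its normalized measure. No smoothness or parity is assumed. Thus the endpoint theorems of Seeger and of Lai hold uniformly in the dimension. The proof decomposes the function by a filling procedure with Gaussian averages. The rough part of the operator is then written as a velocity average of solutions of a transport equation, whose flux is controlled by the Hessian of a heat extension. We also bound the $L^p$ norm of the maximal truncation by $C\max\{p,p/(p-1)\}\|\Omega\|_{L\log L}$ for $1<p<\infty$.

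\section{Introduction}
Let $d\ge1$, and let $\sigma$ be the rotation invariant probability measure on $S^{d-1}$. For $\Omega\in L^1(\sigma)$ and $t>0$ put
\begin{equation}\label{tdef}
 T_{\Omega,t}f(x)=\frac1{|S^{d-1}|}\int_{|y|>t}\frac{\Omega(y/|y|)}{|y|^d}f(x-y)\,dy
 =\int_{S^{d-1}}\Omega(\theta)\int_t^\infty f(x-r\theta)\,\frac{dr}r\,d\sigma(\theta).
\end{equation}
If $f\in L^p(\R^d)$ and $1\le p<\infty$, the integral of the absolute value is locally integrable in $x$. Hence, for almost every $x$, \eqref{tdef} is defined and continuous for all $t>0$. We study the maximal operators
\begin{equation}\label{mdef}
 T_\Omega^*f(x)=\sup_{t>0}|T_{\Omega,t}f(x)|,\qquad
 N_\Omega f(x)=\sup_{t>0}\int_{S^{d-1}}|\Omega(\theta)|\int_t^{2t}|f(x-r\theta)|\,\frac{dr}r\,d\sigma(\theta).
\end{equation}
The size of the kernel is measured by the Luxemburg norm
\[
 \|\Omega\|_{L\log L}=\inf\Big\{a>0:\int\frac{|\Omega|}a\log\Big(e+\frac{|\Omega|}a\Big)\,d\sigma\le1\Big\},
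\]
which is at most an absolute multiple of $\|\Omega\|_{L^2(\sigma)}$.

\subsection{Main result}

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. If $d\ge1$, $\Omega\in L\log L(S^{d-1})$ and $\int\Omega\,d\sigma=0$, then
\begin{equation}\label{w11}
 \lambda\,\big|\{x\in\R^d:T_\Omega^*f(x)>\lambda\}\big|\le C\|\Omega\|_{L\log L}\|f\|_1
\end{equation}
for all $f\in L^1(\R^d)$ and $\lambda>0$. The same inequality holds for $N_\Omega$, without the condition on the mean of $\Omega$.
\end{theorem}

The Riesz transform $R_1$ corresponds to $\Omega(\theta)=\alpha_d\theta_1$ with $\alpha_d$ comparable to $\sqrt d$. Its $L^2(\sigma)$ norm is comparable to one, so \eqref{w11} contains the dimension-free bound for each maximal Riesz transform. It applies equally to every measurable $\Omega$ with mean zero and $|\Omega|\le1$. Already in a fixed dimension, $L\log L$ cannot be replaced by a larger Orlicz class, see \cite{WZ65,Bho23}. In Proposition~\ref{strong} we prove that
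\[
 \|T_\Omega^*f\|_p\le Cp^*\|\Omega\|_{L\log L}\|f\|_p,\qquad p^*=\max\{p,p/(p-1)\},
\]
and this order in $p$ is optimal.

\subsection{Previous results and the endpoint problem}

Calder\'on and Zygmund \cite{CZ56} proved by the method of rotations that $T_\Omega^*$ is bounded on $L^p$, $1<p<\infty$, when $\Omega\in L\log L$ has mean zero. For odd $\Omega$ their method gives a constant independent of $d$. It is one of the standard routes \cite{DR85,Pis88,IM96} to Stein's dimension-free theorem for the Riesz transforms \cite{Ste83}. The method gives nothing at $p=1$, because weak $L^1$ is not normable. Two separate endpoint problems resulted, one about rough kernels and one about large dimension.

For rough kernels in a fixed dimension, Christ \cite{Chr88} and Christ and Rubio de Francia \cite{CR88} proved the weak type $(1,1)$ of the positive maximal operator. The singular integral was treated in the plane in \cite{CR88,Hof88}, in all dimensions by Seeger \cite{See96}, and on homogeneous groups by Tao \cite{Tao99}. For the maximal truncation, Bhojak and Mohanty \cite{BM21} obtained weak type $L\log\log L$. Weak type $(1,1)$ was proved only recently by Lai \cite{Lai25}, and extended by Lai and Xu \cite{LX26}. The constants in these results depend on $d$.

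Stein \cite[p.~203]{Ste86} asked whether the weak-type constant of the Riesz transforms is bounded in $d$. Janakiraman \cite{Jan04} proved the bound $O(\log d)$ for homogeneous kernels satisfying an integral smoothness condition, see also \cite{SS21}. Ouyang, Spector, and Stockdale \cite{OSS26} answered Stein's question with the constant $2$ for the vector transform, and Ba\~nuelos, Hormozi, and Volberg \cite{BHV26} found the best scalar constant. Mao \cite{Mao26}, whose paper is our starting point, obtained a dimension-free bound for the $\ell^2$ norm of the $d$ maximal Riesz truncations.

The proofs in \cite{OSS26,Mao26} rest on the identity $\mathbf R(-\Delta)^{1/2}=-\nabla$, whose right side is a local operator. A general kernel satisfies no identity of this kind. Theorem~\ref{main} shows that, for a scalar operator, size and cancellation alone give the dimension-free endpoint bound. It does not contain the vector-valued theorems of \cite{OSS26,Mao26}. Also, $N_\Omega$ is comparable to the rough maximal function over balls only with constants depending on $d$, and we make no dimension-free claim for the latter.

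\subsection{Notation and outline of the proof}

All constants, including those implicit in $\lesssim$, are absolute. The letters $G,W$ denote independent standard Gaussian vectors in $\R^d$. We put
\[
 H_tf(x)=\E f(x-\sqrt t\,G),\qquad J_\ell=\int_0^\infty e^{-u}H_{\ell^2u}\,du,\qquad H_*f=\sup_{t>0}H_t|f|.
\]
The Fourier symbols of $H_t$ and $J_\ell$ are $e^{-t|\xi|^2/2}$ and $(1+\ell^2|\xi|^2/2)^{-1}$. We write $n(D)$ for the multiplier with symbol $n$. For a finite sequence of functions,
\[
 \cM(F_k):=\max_m\Big|\sum_{k\ge m}F_k\Big|.
\]
We use three classical maximal inequalities, all with absolute constants:
\begin{equation}\label{class}
 \|H_*f\|_2\lesssim\|f\|_2,\qquad
 \Big\|\sup_{t>0}\frac1t\int_0^tH_u|f|\,du\Big\|_{1,\infty}\lesssim\|f\|_1,\qquad
 \|\mathcal H_vf\|_2\lesssim\|f\|_2 .
\end{equation}
Here $\mathcal H_vf(x)=\sup_{R>0}R^{-1}\int_0^R|f(x+rv)|\,dr$ for $v\in\R^d$. The first two are Stein's maximal theorem and the Hopf--Dunford--Schwartz theorem \cite[Chapters~II and~III]{Ste70}. The third is the Hardy--Littlewood theorem on the line.

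In Section~\ref{s2} we restate the theorem for Gaussian averages, in the spirit of \cite{Pis88}, and prove the $L^2$ estimates. Section~\ref{s3} replaces the Calder\'on--Zygmund decomposition. We split $f$ into pieces $f_j$ and move each piece by Gaussian steps of size at most $2^{j+1}$, so that the total displaced density is bounded. The construction resembles the filling scheme of Chacon and Ornstein \cite{CO60} and the covering argument of Stein and Str\"omberg \cite{StSt83}. It plays the role of the obstacle decomposition in \cite{OSS26} and of the coupling in \cite{Mao26}.

The main estimate concerns the high frequencies produced by $f_j$ at scale $2^{j+s}$. Seeger \cite{See96} splits the kernel into narrow sectors and uses the small overlap of their frequency supports. We use Gaussian sectors with directions $v+\varepsilon G$. The contribution of such a sector solves a transport equation with velocity $v$, and the gain comes from the velocity averaging argument of \cite{GLPS88}, in the form with a full derivative on the right \cite{PS98}. The version we need is proved in Section~\ref{s4}. The obvious bound for the flux in this equation loses a factor $\sqrt d$. Section~\ref{s5} removes this loss and then treats the supremum over truncations. We complete the proof in Section~\ref{s6} and obtain the strong bounds in Section~\ref{s7}.

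\section{Gaussian averages and frequency estimates}\label{s2}

Fix $0\le\varphi\in C_c^\infty((1/2,2))$ with $\sum_{k\in\mathbb Z}\varphi(2^{-k}r)=1$ for $r>0$. For a Borel function $\omega:\R^d\to\mathbb C$ with $\E|\omega(G)|<\infty$, define
\begin{equation}\label{Tk}
 dm_k(r)=\frac{\varphi(2^{-k}r)}{\log2}\,\frac{dr}r,\qquad
 T_k^\omega f(x)=\int\E\big[\omega(G)f(x-rG)\big]\,dm_k(r).
\end{equation}
Each $m_k$ is a probability measure, so $T_k^\omega$ has norm at most $\E|\omega(G)|$ on $L^1$. From now on we assume that
\begin{equation}\label{norm}
 \E\big[|\omega(G)|\log(e+|\omega(G)|)\big]\le1,
\end{equation}
and write $\beta(u)=\E[|\omega(G)|\one_{\{|\omega(G)|>u\}}]$. At most $4\log(e+u)$ integers $n\ge0$ satisfy $2^{n/2}<u$, and $\beta$ is nonincreasing. Therefore
\begin{equation}\label{beta}
 \E|\omega(G)|\le1,\qquad\sum_{n\ge0}\beta(2^{n/2})\le4,\qquad\sum_{n\ge0}\beta(2^{n/48})\le96 .
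\end{equation}
Theorem~\ref{main} will follow from the next statement. The sets $A_k$ are needed only in Section~\ref{s7}.

\begin{theorem}\label{gauss}
Let $\omega$ satisfy \eqref{norm} and $\E\,\omega(G)=0$. For every $N\ge0$, all Borel sets $A_0\subset\dots\subset A_N$ and every $f\in L^1(\R^d)$,
\[
 \big\|\cM\big(T_k^\omega(\one_{A_k}f)\big)_{0\le k\le N}\big\|_{1,\infty}\lesssim\|f\|_1 .
\]
\end{theorem}

Let $\cP_l$ be the Fourier projection onto $\{2^{-l-1}<|\xi|\le2^{-l}\}$. For a symbol $n$, let $n_l$ be the supremum of $|n|$ on this annulus, and put $\|n\|_*=\sum_{l\in\mathbb Z}n_l$. The next two propositions are close to \cite[Section~3]{Mao26}.

\begin{proposition}\label{mult}
Let $(F_k)$ be a finite sequence in $L^2$ such that $\sum_k\|\cP_{k+l}F_k\|_2^2\le K^2$ for every $l\in\mathbb Z$. Then $\|\cM(n(2^kD)F_k)\|_2\lesssim\|n\|_*K$.
\end{proposition}

\begin{proof}
Consider first a finite sequence with $u_i=\cP_iu_i$, and put $u=\sum_iu_i$. On the $i$th annulus the symbol of $H_{4^m}$ differs from $\one_{\{i\ge m\}}$ by $O(4^{-|i-m|})$. Thus
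\[
 \sum_m\Big\|\sum_{i\ge m}u_i-H_{4^m}u\Big\|_2^2\lesssim\sum_i\|u_i\|_2^2 .
\]
With \eqref{class}, this gives $\|\cM(u_i)\|_2^2\lesssim\sum_i\|u_i\|_2^2$. For fixed $l$, take $u_{k+l}=n(2^kD)\cP_{k+l}F_k$. The corresponding maximal function has $L^2$ norm $O(n_lK)$, and we sum in $l$.
\end{proof}

\begin{proposition}\label{mono}
If $0=F_0\le F_1\le\dots\le F_N\le1$ and $F_N\in L^1$, then $\sum_k\|\cP_{k+l}F_k\|_2^2\lesssim\|F_N\|_1$ for every $l\in\mathbb Z$.
\end{proposition}

\begin{proof}
Put $K_k=H_{4^{k+l}}$. The symbol of $K_k-K_{k+1}$ is nonnegative, and it is bounded below on the annulus of $\cP_{k+l}$. Summation by parts gives
\[
 \sum_{k=0}^N\int F_k\,(K_k-K_{k+1})F_k
 \le\sum_{k=1}^N\int(F_k-F_{k-1})\,K_k(F_k+F_{k-1})\le2\|F_N\|_1 .\qedhere
\]
\end{proof}

We have $T_k^\omega=n^\omega(2^kD)$, where $n^\omega(\xi)=\E[\omega(G)\Phi(\xi\cdot G)]$ and $\Phi(u)=\int e^{-iru}\,dm_0(r)$. The function $\Phi$ is Schwartz, $|\Phi|\le1$ and $\Phi(0)=1$. Since $\xi\cdot G$ is a real Gaussian of variance $|\xi|^2$,
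\begin{equation}\label{phi}
 \E|\Phi(\xi\cdot G)|\lesssim|\xi|^{-1},\qquad\E|\Phi(\xi\cdot G)-1|\lesssim|\xi| .
\end{equation}
Suppose that $\E\,\omega(G)=0$, and let $R=\max\{|\xi|,|\xi|^{-1}\}$. Splitting $\omega$ at height $R^{1/2}$, we obtain $|n^\omega(\xi)|\lesssim R^{-1/2}+\beta(R^{1/2})$. By \eqref{beta},
\begin{equation}\label{symb}
 \|n^\omega\|_*\lesssim1 .
\end{equation}

\section{A filling decomposition}\label{s3}

Fix $N\ge0$ and a bounded Borel function $f\ge0$ with $M:=\|f\|_1<\infty$. We decompose $f$ at height one, using the scales $0\le k\le N$.

\subsection{Construction of the bounded density}

\begin{proposition}\label{fill}
There are Borel sets $E$ and $\R^d=B_0\supset B_1\supset\dots\supset B_{N+1}$ such that
\begin{equation}\label{exc}
 |E|\le6M,\qquad\sum_{k=0}^NT_k^{|\omega|}(\one_{B_k}f)\le1\quad\text{on }\R^d\setminus E .
\end{equation}
Put $f_j=\one_{B_j\setminus B_{j+1}}f$ for $0\le j\le N$. There are Borel functions $a_j(y,\rho,z)$, which vanish unless $1/2\le\rho\le2^{j+1}$, such that
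\begin{equation}\label{abd}
 0\le a_j(y,\rho,z)\le3(2^j/\rho)^{1/2},\qquad
 \int\E\,a_j(y,\rho,G)\,\frac{d\rho}\rho=1\quad(y\in B_j\setminus B_{j+1}),
\end{equation}
and the functions
\begin{equation}\label{gdef}
 g_{j,\rho}(x)=\E\big[f_j(x-\rho G)\,a_j(x-\rho G,\rho,G)\big],\qquad g_j=\int g_{j,\rho}\,\frac{d\rho}\rho
\end{equation}
satisfy $\sum_jg_j\le1$.
\end{proposition}

\begin{proof}
Start with $B_0=\R^d$ and $\mu_0=0$. Given $B_k$ and $0\le\mu_k\le1$, define
\begin{gather*}
 \nu_k=T_k^{|\omega|}(\one_{B_k}f),\qquad
 \alpha_k=\min\{1,(1-\mu_k)/\nu_k\},\qquad\mu_{k+1}=\mu_k+\alpha_k\nu_k,\\
 q_k(y)=\int\E\big[|\omega(G)|\alpha_k(y+rG)\big]\,dm_k(r),\qquad
 B_{k+1}=\{q_0+\dots+q_k<5\},
\end{gather*}
with $\alpha_k=1$ where $\nu_k=0$. Then $\mu_{k+1}\le1$ and $0\le q_k\le1$. By Fubini's theorem,
\[
 \int\mu_{N+1}=\int f\sum_{k=0}^Nq_k\one_{B_k}\le6M .
\]
Let $E=\{\mu_{N+1}=1\}$. If $\alpha_k(x)<1$, then $\mu_{k+1}(x)=1$ and $x\in E$. Outside $E$ we therefore have $\sum_k\nu_k=\mu_{N+1}$. This proves \eqref{exc}.

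For $y\in B_j\setminus B_{j+1}$ put
\[
 a_j(y,\rho,z)=\frac1{Z(y)}\sum_{i=0}^j|\omega(z)|\one_{\{|\omega(z)|\le2^{(j-i)/2}\}}\,\alpha_i(y+\rho z)\,\frac{\varphi(2^{-i}\rho)}{\log2},
\]
where $Z(y)$ is chosen so that the integral in \eqref{abd} equals one. Put $a_j=0$ for all other $y$. By \eqref{beta},
\[
 Z(y)\ge\sum_{i\le j}q_i(y)-\sum_{n\ge0}\beta(2^{n/2})\ge1 .
\]
Since $\varphi(2^{-i}\rho)\ne0$ implies $2^{-i}<2/\rho$, the pointwise bound in \eqref{abd} follows. Finally, $\sum_{j\ge i}f_j\le\one_{B_i}f$, so
\[
 \sum_jg_j\le\sum_j\sum_{i\le j}\alpha_iT_i^{|\omega|}f_j\le\sum_i\alpha_i\nu_i\le1 .\qedhere
\]
\end{proof}

The function $g_{j,\rho}$ is the density of $y+\rho G$ when $(y,G)$ carries the weight $f_j(y)a_j(y,\rho,G)$. Write $M_j=\|f_j\|_1=\|g_j\|_1$. Then $\sum_jM_j\le M$, and for every set $I$ of indices,
\begin{equation}\label{gL2}
 \Big\|\sum_{j\in I}g_j\Big\|_2^2\le\sum_{j\in I}M_j .
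\end{equation}
For a Borel set $A$, let $f_j^A=\one_Af_j$, and define $g_{j,\rho}^A$ and $g_j^A$ by \eqref{gdef} with $f_j^A$ in place of $f_j$. Thus $g_j^A\le g_j$, and $g_j^A$ increases with $A$.

\subsection{Comparison at larger scales}

For $R\ge2^{j+2}$, $z\in\R^d$ and $\rho\le2^{j+1}$, write
\begin{equation}\label{rot}
 b=\rho/R\le\tfrac12,\qquad z'=bz+\sqrt{1-b^2}\,W,\qquad z''=\sqrt{1-b^2}\,z-bW .
\end{equation}
Then
\begin{equation}\label{split}
 Rz=\rho z'+\sqrt{R^2-\rho^2}\,z'' .
\end{equation}
When $z=G$, the vectors $z'$ and $z''$ are independent standard Gaussians. Define
\begin{equation}\label{wdef}
 w_j(y,R,z)=\int\E_W\,a_j(y,\rho,z')\,\frac{d\rho}\rho .
\end{equation}
Writing the expectation as an integral against the Gaussian density of $z'$, we see that $w_j$ is smooth in $R$.

\begin{proposition}\label{comp}
For $y\in B_j\setminus B_{j+1}$ and $R\ge2^{j+2}$,
\begin{equation}\label{west}
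 \E|w_j(y,R,G)-1|+\E|R\,\partial_Rw_j(y,R,G)|\lesssim2^j/R .
\end{equation}
For every Borel set $A$ and every $\ell\ge2^j$,
\begin{equation}\label{canc}
 \|J_\ell(f_j^A-g_j^A)\|_1\lesssim2^j\ell^{-1}M_j .
\end{equation}
\end{proposition}

\begin{proof}
The Mehler operator $O_ba(z)=\E_Wa(z')$ multiplies Hermite polynomials of degree $n$ by $b^n$. For $n\ge1$ and $b\le1/2$ we have $nb^n\le b$. Hence both $O_ba-\E a(G)$ and $b\,\partial_bO_ba$ have Gaussian $L^2$ norm at most $b\|a\|_\infty$. By \eqref{abd}, the left side of \eqref{west} is at most
\[
 6\int_0^{2^{j+1}}\frac\rho R\Big(\frac{2^j}\rho\Big)^{1/2}\frac{d\rho}\rho\lesssim\frac{2^j}R .
\]

Put $t_0=4^{j+2}$ and let $t=R^2\ge t_0$. Under the weight $f_j^A(y)$, the density of $y+RG$ is $H_tf_j^A$. Under the weight $f_j^A(y)w_j(y,R,G)$ it is $\int H_{t-\rho^2}g_{j,\rho}^A\,d\rho/\rho$, by \eqref{split}. Therefore \eqref{west} gives
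\begin{equation}\label{hcomp}
 \Big\|H_tf_j^A-\int H_{t-\rho^2}g_{j,\rho}^A\,\frac{d\rho}\rho\Big\|_1\lesssim2^jt^{-1/2}M_j .
\end{equation}
We have $J_\ell=\int_0^\infty\pi(t)H_t\,dt$ with $\pi(t)=\ell^{-2}e^{-t/\ell^2}$. Let $0\le\rho^2\le t_0$. Since $\pi$ is decreasing, the kernel of $\int_{t_0}^\infty\pi(t)H_{t-\rho^2}\,dt$ lies below that of $J_\ell$. Its mass is $e^{-t_0/\ell^2}$, so the two kernels differ by at most $t_0/\ell^2$ in $L^1$. Integrate \eqref{hcomp} against $\pi$ over $t\ge t_0$. It follows that the left side of \eqref{canc} is $O((2^j/\ell+t_0/\ell^2)M_j)$, which proves \eqref{canc}.
\end{proof}

\section{Velocity averages}\label{s4}

Let $0<\varepsilon\le1/2$. Let $v$ be a centered Gaussian vector with covariance $(1-\varepsilon^2)\mathrm{Id}$, independent of $G$ and $W$.

\begin{proposition}\label{aver}
For $k$ in a finite set, let $\ell_k>0$. Let $h_k\in L^2$, $V_k\in L^2(\R^d;\mathbb C^d)$ and $S_k\in L^1$ depend measurably on $v$ and satisfy
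\begin{equation}\label{kin}
 v\cdot\nabla h_k+\varepsilon\dv V_k=S_k
\end{equation}
in distributions. Put $h=\sum_k(1-J_{\ell_k})h_k$ and $V=\sum_k(1-J_{\ell_k})V_k$. Assume that the expectations below are finite. For each $\delta>0$ we can write $\E_vh=X+Y$ with
\[
 \|X\|_2^2\lesssim\delta\,\E_v\|h\|_2^2+\varepsilon^2\delta^{-2}\,\E_v\|V\|_2^2,\qquad
 \|Y\|_1\lesssim\delta^{-1}\sum_k\ell_k\,\E_v\|S_k\|_1 .
\]
\end{proposition}

\begin{proof}
Write $u=\xi\cdot v$ and $L=u^2+\delta^2|\xi|^2$. Fourier transformation of \eqref{kin} gives
\begin{equation}\label{three}
 \widehat h=\frac{\delta^2|\xi|^2}L\,\widehat h-\frac{\varepsilon u}L\,\xi\cdot\widehat V-\sum_k\frac{iu}L\,(1-\widehat{J_{\ell_k}})\,\widehat{S_k}.
\end{equation}
Let $\widehat X$ be the expectation of the first two terms and $\widehat Y$ that of the last. The variable $u/|\xi|$ has a bounded density, so $\E_v(\delta^2|\xi|^2/L)^2\lesssim\delta$. Also $|u||\xi|/L\le1/(2\delta)$. The bound for $X$ follows from Cauchy--Schwarz in $v$ and Plancherel's theorem.

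For $Y$, it suffices to show that $iuL^{-1}(1-\widehat{J_\ell})$ is the Fourier transform of a measure of total variation $O(\ell/\delta)$. Put $\kappa_t(u)=iue^{-tu^2}$. For $\tau>0$,
\begin{equation}\label{shift}
 \frac{iu}L\big(1-e^{-\tau\delta^2|\xi|^2}\big)
 =\int_0^\infty\big(\kappa_t(u)-\one_{\{t>\tau\}}\kappa_{t-\tau}(u)\big)e^{-t\delta^2|\xi|^2}\,dt .
\end{equation}
By scaling, $\kappa_t$ and $\partial_t\kappa_t$ are Fourier transforms of functions on $\R$ with $L^1$ norms $O(t^{-1/2})$ and $O(t^{-3/2})$. Substituting $u=\xi\cdot v$ transports these functions to measures on the line $\R v$ and does not increase their total variation. The factor $e^{-t\delta^2|\xi|^2}$ is the transform of a probability measure. Thus \eqref{shift} is the transform of a measure whose total variation is at most a multiple of
\[
 \int_0^{2\tau}t^{-1/2}\,dt+\int_{2\tau}^\infty\tau t^{-3/2}\,dt\lesssim\sqrt\tau .
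\]
Take $\tau=\ell^2r/(2\delta^2)$ and integrate against $e^{-r}\,dr$.
\end{proof}

\section{The high-frequency estimate}\label{s5}

We keep the decomposition of Section~\ref{s3}. Fix an integer $s\ge6$, and put
\[
 \varepsilon=2^{-s/2},\qquad\gamma=2^{-s/24},\qquad\ell_k=\varepsilon2^k .
\]
Throughout this section $s\le k\le N$ and $j=k-s$.

\begin{proposition}\label{high}
Let $\eta:\R^d\to\mathbb C$ be a Borel function with $|\eta|\le1$, and let $A_k$ be Borel sets. Then
\begin{equation}\label{hest}
 \big|\big\{\cM\big((1-J_{\ell_k})T_k^\eta f_j^{A_k}\big)>5\gamma\big\}\big|\lesssim\gamma^2M .
\end{equation}
\end{proposition}

\subsection{The transport equation}

Let $v$ be as in Section~\ref{s4}, so that $\theta=v+\varepsilon G$ is a standard Gaussian vector. For fixed $v$ and a function $\zeta(y,r,z)$, let $[\zeta]_k$ be the density of $y+r\theta$ under the weight $f_j(y)\zeta(y,r,G)$. That is, for test functions $\phi$,
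\begin{equation}\label{brack}
 \int[\zeta]_k\,\phi=\iint f_j(y)\,\E_G\big[\zeta(y,r,G)\,\phi(y+r\theta)\big]\,dm_k(r)\,dy .
\end{equation}
Fix a smooth $\psi:\R\to[0,1]$ which vanishes on $(-\infty,1/2]$ and equals one on $[1,\infty)$. On the support of $m_k$ we have $\varepsilon r\ge2^{j+2}$, so we may define
\[
 w(y,r,z)=w_j(y,\varepsilon r,z),\qquad\chi=\psi(w).
\]
Since $2^j/(\varepsilon r)\le2\varepsilon$ there, \eqref{west} implies, for $y\in B_j\setminus B_{j+1}$,
\begin{equation}\label{chi}
 \chi\le2w,\qquad\E|1-\chi(y,r,G)|+\E|r\,\partial_r\chi(y,r,G)|\lesssim\varepsilon .
\end{equation}
With $\zeta=\one_{A_k}(y)\,\eta(v+\varepsilon z)\,\chi(y,r,z)$, put
\[
 h_k=[\zeta]_k,\qquad V_k=[z\zeta]_k,\qquad F_k=\E_vh_k .
\]
If $\chi$ were replaced by one, $F_k$ would equal $T_k^\eta f_j^{A_k}$. Hence
\begin{equation}\label{trunc}
 \|T_k^\eta f_j^{A_k}-F_k\|_1\lesssim\varepsilon M_j .
\end{equation}

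Pair $vh_k+\varepsilon V_k$ with $\nabla\phi$. In \eqref{brack} this produces the factor $\theta\cdot\nabla\phi(y+r\theta)=\partial_r[\phi(y+r\theta)]$. We integrate by parts in $r$. The rough factor $\one_{A_k}(y)\eta(\theta)$ does not depend on $r$, so the derivative falls only on $\chi$ and on the density of $m_k$. By \eqref{chi}, we obtain functions $S_k$ such that, for every $v$,
\begin{equation}\label{trans}
 v\cdot\nabla h_k+\varepsilon\dv V_k=S_k,\qquad\|S_k\|_1\lesssim2^{-k}M_j .
\end{equation}

\subsection{Square integrability of the flux}

With $t=\varepsilon^2r^2-\rho^2$, define
\[
 u_k(x)=\iint H_tg_{j,\rho}(x-rv)\,\frac{d\rho}\rho\,dm_k(r),\qquad
 \Psi_k(x)=\iint t\,H_tg_{j,\rho}(x-rv)\,\frac{d\rho}\rho\,dm_k(r).
\]
Here $t\ge\frac34\varepsilon^2r^2$, so these functions and all their derivatives belong to $L^2\cap L^\infty$. By \eqref{split} and \eqref{wdef}, $[w]_k=u_k$. In particular,
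\begin{equation}\label{hu}
 |h_k|\le2u_k .
\end{equation}
For $V_k$ we cannot use the length of $G$, which is about $\sqrt d$. Instead we estimate the second moment of $G$ in one direction at a time.

\begin{proposition}\label{flux}
Let $I$ be a set of indices $k$, and let $c_k$ be measurable functions with $|c_k|\le1$. For every $v$, each of the functions
\[
 \sum_{k\in I}(1+J_{\ell_k})u_k,\qquad\sum_{k\in I}c_kV_k,\qquad\sum_{k\in I}J_{\ell_k}(c_kV_k)
\]
has $L^2$ norm at most $C(\sum_{k\in I}M_{k-s})^{1/2}$.
\end{proposition}

\begin{proof}
Fix a unit vector $e\in\R^d$ and use \eqref{rot} with $R=\varepsilon r$. Since $z=(z''+bW)/\sqrt{1-b^2}$,
\[
 (e\cdot z)^2\le3(e\cdot z'')^2+3b^2(e\cdot W)^2 .
\]
Multiply by $a_j(y,\rho,z')$, take $\E_W$, and integrate against $d\rho/\rho$. Applying the pointwise bound in \eqref{abd} to the last term, we obtain
\[
 w\,(e\cdot z)^2\le3\Theta_e+C,\qquad
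 \Theta_e(y,r,z):=\int\E_W\big[a_j(y,\rho,z')(e\cdot z'')^2\big]\,\frac{d\rho}\rho .
\]
We have $w\ge1/2$ wherever $\chi\ne0$. Therefore
\[
 \chi|e\cdot z|\le\chi+2\chi w\,(e\cdot z)^2\lesssim w+\Theta_e .
\]
The identity $\E[(e\cdot G)^2g(x-\sqrt t\,G)]=H_tg(x)+t\,\partial_e^2H_tg(x)$, together with \eqref{split}, gives $[\Theta_e]_k=u_k+\partial_e^2\Psi_k$. Consequently
\begin{equation}\label{Vpt}
 |e\cdot V_k|\le C\,(2u_k+\partial_e^2\Psi_k).
\end{equation}

The right side of \eqref{Vpt} contains no absolute value, so we can sum in $k$ before choosing $e$. Put
\[
 u=\sum_{k\in I}(1+J_{\ell_k})u_k,\qquad\Psi=\sum_{k\in I}(1+J_{\ell_k})\Psi_k,
\]
and let $V$ be either of the two vector fields in the statement. Since $J_{\ell_k}$ preserves positivity, $|e\cdot V|\le C(2u+\partial_e^2\Psi)$ almost everywhere. Taking the supremum over a countable dense set of unit vectors gives
\[
 |V|\lesssim u+|\nabla^2\Psi|,
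\]
where the Hessian carries the Hilbert--Schmidt norm. By Plancherel's theorem, $\|\nabla^2\Psi\|_2=\|\Delta\Psi\|_2$.

It remains to estimate $u$ and $\Delta\Psi$, which we do by duality. For $\phi\in L^2$ let
\[
 \phi^*=\sup_{t>0}\big(|H_t\phi|+|t\Delta H_t\phi|\big),\qquad\phi^\sharp=\phi^*+H_*\phi^* .
\]
For $Q_t=t\Delta H_t\phi$ we have $\sup_t|Q_t|^2\le\int_0^\infty(|Q_t|^2+|t\partial_tQ_t|^2)\,dt/t$. By Plancherel, the integral of the right side over $\R^d$ is an absolute multiple of $\|\phi\|_2^2$. Together with \eqref{class}, this shows that $\|\phi^\sharp\|_2\lesssim\|\phi\|_2$. Moving all convolutions onto $\phi$, we find
\[
 \Big|\int u\,\phi\Big|+\Big|\int\Delta\Psi\,\phi\Big|
 \lesssim\sum_{k\in I}\int g_{k-s}(x)\int\phi^\sharp(x+rv)\,dm_k(r)\,dx
 \lesssim\int\Big(\sum_{k\in I}g_{k-s}\Big)\mathcal H_v\phi^\sharp .
\]
Now apply \eqref{gL2} and \eqref{class}.
\end{proof}

\subsection{Maximal tails}

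To treat the supremum over truncations, we group the scales at each point according to a smooth cumulative majorant. The number of groups will not depend on $N$.

\begin{proof}[Proof of Proposition~\ref{high}]
Put $D_k=(1-J_{\ell_k})F_k$. By \eqref{hu},
\[
 |D_k|\le U_k:=2(1+J_{\ell_k})\E_vu_k=2(1+J_{\ell_k})\iint H_{r^2-\rho^2}g_{j,\rho}\,\frac{d\rho}\rho\,dm_k(r).
\]
In this integral $r^2-\rho^2>4^{k-2}$. Thus $U_k=H_{4^{k-2}}\widetilde U_k$, where $\widetilde U_k$ is given by the same formula with time $r^2-\rho^2-4^{k-2}$. Duality and the bound for $H_*$ give $\|\widetilde U_k\|_2\lesssim\|g_j\|_2\le M_j^{1/2}$. By Plancherel, $\|\nabla U_k\|_2\lesssim2^{-k}M_j^{1/2}$. Let $\Lambda_k=\sum_{i\ge k}U_i$. Proposition~\ref{flux} and Young's inequality for sequences imply
\begin{equation}\label{Lam}
 \|\Lambda_s\|_2^2\lesssim M,\qquad\sum_k4^k\|\nabla\Lambda_k\|_2^2\lesssim M .
\end{equation}

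For an integer $n\ge0$, define the Lipschitz functions
\[
 c_k^n=\min\{1,(n+1-\Lambda_k/\gamma)_+\}.
\]
They do not depend on $v$. Given $x$ and $s\le m\le N$, choose $n=\lceil\Lambda_m(x)/\gamma\rceil$. Then $c_k^n(x)=1$ for $k\ge m$. The indices $k<m$ with $c_k^n(x)\ne0$ form an interval $k_0\le k<m$, possibly empty, and the sum of $|D_k(x)|$ over this interval is at most $\Lambda_{k_0}(x)-\Lambda_m(x)\le2\gamma$. Therefore
\begin{equation}\label{group}
 \cM(D_k)\le2\gamma+\max_{0\le n\le\lceil\gamma^{-2}\rceil}\Big|\sum_kc_k^nD_k\Big|
 \qquad\text{on }\{\Lambda_s\le\gamma^{-1}\}.
\end{equation}
By \eqref{Lam}, the complement of this set has measure $O(\gamma^2M)$.

Fix $n$ and write $c_k=c_k^n$. From \eqref{Lam} and Cauchy--Schwarz,
\begin{equation}\label{cgrad}
 \sum_k\ell_kM_j^{1/2}\|\nabla c_k\|_2\lesssim\varepsilon\gamma^{-1}M .
\end{equation}
Proposition~\ref{flux} with $I=\{k\}$ and \eqref{hu} show that $h_k$, $V_k$ and $F_k$ have $L^2$ norms $O(M_j^{1/2})$. We write
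\begin{equation}\label{comm}
 \sum_kc_kD_k=\E_v\sum_k(1-J_{\ell_k})(c_kh_k)+\sum_k\big(J_{\ell_k}(c_kF_k)-c_kJ_{\ell_k}F_k\big).
\end{equation}
The kernel of $J_{\ell_k}$ is the law of a centered random vector $Z$ with covariance $\ell_k^2\,\mathrm{Id}$. Hence $\E\|c_k(\cdot-Z)-c_k\|_2^2\le\ell_k^2\|\nabla c_k\|_2^2$, and the $k$th commutator in \eqref{comm} has $L^1$ norm at most $\ell_k\|\nabla c_k\|_2\|F_k\|_2$. By \eqref{cgrad}, the sum of these norms is $O(\varepsilon\gamma^{-1}M)$.

By \eqref{trans}, the pair $(c_kh_k,c_kV_k)$ solves \eqref{kin} with right side
\[
 S_k'=c_kS_k+h_k\,v\cdot\nabla c_k+\varepsilon V_k\cdot\nabla c_k .
\]
Since $\E_v\|v\cdot\nabla c_k\|_2^2\le\|\nabla c_k\|_2^2$,
\[
 \sum_k\ell_k\,\E_v\|S_k'\|_1\lesssim\sum_k\ell_k\big(2^{-k}M_j+M_j^{1/2}\|\nabla c_k\|_2\big)\lesssim\varepsilon\gamma^{-1}M .
\]
Proposition~\ref{flux} and \eqref{hu} bound the $L^2$ norms of $\sum_k(1-J_{\ell_k})(c_kh_k)$ and $\sum_k(1-J_{\ell_k})(c_kV_k)$ by $CM^{1/2}$, uniformly in $v$. We apply Proposition~\ref{aver} with $\delta=\varepsilon^{1/2}$ and add the commutators to the $L^1$ part. This gives
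\[
 \sum_kc_kD_k=X+Y,\qquad\|X\|_2^2\lesssim\varepsilon^{1/2}M,\qquad\|Y\|_1\lesssim\varepsilon^{1/2}\gamma^{-1}M .
\]
Thus $|\sum_kc_k^nD_k|$ exceeds $2\gamma$ on a set of measure $O(\varepsilon^{1/2}\gamma^{-2}M)$. There are $O(\gamma^{-2})$ values of $n$ in \eqref{group}, and $\varepsilon^{1/2}=\gamma^6$. Hence
\[
 |\{\cM(D_k)>4\gamma\}|\lesssim\gamma^2M .
\]
Finally, by \eqref{trunc}, $\sum_k|(1-J_{\ell_k})T_k^\eta f_j^{A_k}-D_k|$ exceeds $\gamma$ on a set of measure $O(\varepsilon\gamma^{-1}M)$. This proves \eqref{hest}.
\end{proof}

\section{Summation and passage to hard truncations}\label{s6}

\begin{proof}[Proof of Theorem~\ref{gauss}]
For fixed $N$ the maximal operator is sublinear and bounded on $L^1$. We may therefore assume that $f$ is bounded, Borel and nonnegative. By homogeneity, it suffices to bound the maximal function by an absolute constant outside a set of measure $O(M)$.

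Write $T_k=T_k^\omega$, $b_{j,k}=f_j^{A_k}-g_j^{A_k}$ and $\Gamma_k=\sum_{j<k}g_j^{A_k}$. Since $f=\one_{B_k}f+\sum_{j<k}f_j$,
\begin{equation}\label{dec}
 T_k(\one_{A_k}f)=T_k(\one_{A_k\cap B_k}f)+T_k\Gamma_k+\sum_{s=1}^kT_kb_{k-s,k}.
\end{equation}
By \eqref{exc}, the first terms contribute at most one outside $E$. The sequence $\Gamma_k$ increases, $\Gamma_0=0$, $\Gamma_N\le1$ and $\|\Gamma_N\|_1\le M$. Propositions~\ref{mult} and~\ref{mono}, with \eqref{symb}, give $\|\cM(T_k\Gamma_k)\|_2^2\lesssim M$. The terms with $s\le5$ have total $L^1$ norm at most $10M$.

For $s\ge6$, put $\omega_s=\omega\one_{\{|\omega|\le2^{s/48}\}}$. With $j=k-s$ and $\ell_k=2^{k-s/2}$,
\begin{equation}\label{four}
 T_kb_{j,k}=T_k^{\omega-\omega_s}b_{j,k}+T_k^{\omega_s}J_{\ell_k}b_{j,k}
 -(1-J_{\ell_k})T_k^{\omega_s}g_j^{A_k}+(1-J_{\ell_k})T_k^{\omega_s}f_j^{A_k}.
\end{equation}
By \eqref{canc} and \eqref{beta}, the sum over $k$ and $s$ of the $L^1$ norms of the first two terms is at most a multiple of
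\[
 \sum_{s\ge6}\big(\beta(2^{s/48})+2^{-s/2}\big)M\lesssim M .
\]
The third term has the form $n(2^kD)g_j^{A_k}$. By \eqref{phi},
\[
 |n(\xi)|\lesssim2^{s/48}\min\{1,2^{-s}|\xi|^2\}\,|\xi|^{-1},
 \qquad\text{so that}\qquad\|n\|_*\lesssim2^{s/48-s/2}.
\]
Since $\sum_k\|g_{k-s}^{A_k}\|_2^2\le M$, Proposition~\ref{mult} bounds the corresponding maximal function in $L^2$ by $C2^{s/48-s/2}M^{1/2}$. These bounds are summable in $s$.

For the fourth term, apply Proposition~\ref{high} to $\eta=2^{-s/48}\omega_s$. Its maximal function is at most $5\cdot2^{-s/48}$ outside a set of measure $O(2^{-s/12}M)$. Both quantities are summable in $s$. Chebyshev's inequality for the $L^1$ and $L^2$ terms finishes the proof.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{main}]
Normalize $\|\Omega\|_{L\log L}=1$ and put $\omega(z)=\Omega(z/|z|)$, so that \eqref{norm} holds. Write
\[
 \mathcal S^\omega f=\sup_{m\le n}\Big|\sum_{k=m}^nT_k^\omega f\Big|,\qquad m,n\in\mathbb Z .
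\]
If $\Omega$ has mean zero, then Theorem~\ref{gauss} with $A_k=\R^d$, dilation and monotone convergence show that $\|\mathcal S^\omega f\|_{1,\infty}\lesssim\|f\|_1$. For arbitrary $\Omega$, the same bound holds with $\omega'=|\omega|-\E|\omega(G)|$ in place of $\omega$, since an absolute multiple of $\omega'$ satisfies \eqref{norm}.

The variables $|G|$ and $G/|G|$ are independent. Therefore
\[
 (\log2)\,T_k^\omega f(x)=\int\Omega(\theta)\int_0^\infty f(x-r\theta)\,p_k(r)\,\frac{dr}r\,d\sigma(\theta),\qquad
 p_k(r)=\E\,\varphi(2^{-k}r/|G|).
\]
For $u>0$ we have $\mathbb P(|G|\ge u\sqrt d)\le1/u$. Moreover,
\[
 \mathbb P(|G|\le\sqrt d/u)\le e^{1/2}\,\E e^{-u^2|G|^2/(2d)}=e^{1/2}(1+u^2/d)^{-d/2}\le e^{1/2}/u .
\]
The function $\sum_{k\ge0}\varphi(2^{-k}\,\cdot)$ vanishes on $(0,1/2]$ and equals one on $[1,\infty)$. It follows that
\begin{equation}\label{cut}
 \Big|\one_{\{r>t\}}-\sum_{k\ge m}p_k(r)\Big|\lesssim\min\{r/t,t/r\}
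 \qquad\text{if }2^m\sqrt d\le t<2^{m+1}\sqrt d .
\end{equation}
Summing the error over the intervals $[2^it,2^{i+1}t]$, $i\in\mathbb Z$, we obtain
\begin{equation}\label{pt1}
 T_\Omega^*f\lesssim\mathcal S^\omega f+N_\Omega f\qquad\text{almost everywhere}.
\end{equation}
Now apply \eqref{cut} at $2^{-k_0}t$ and at $2^{k_0}t$, where $k_0$ is a large absolute integer. This shows that $\sum_{|k-m|\le k_0}p_k\ge1/2$ on $[t,2t]$. Hence $N_\Omega f\lesssim\sup_kT_k^{|\omega|}|f|$. Since $T_k^1=\int H_{r^2}\,dm_k(r)$, we conclude that
\begin{equation}\label{pt2}
 N_\Omega f\lesssim\mathcal S^{\omega'}|f|+\sup_{t>0}\frac1t\int_0^tH_u|f|\,du .
\end{equation}
Both assertions of the theorem follow from \eqref{pt1}, \eqref{pt2} and \eqref{class}.
\end{proof}

\section{Dependence on the Lebesgue exponent}\label{s7}

For odd $\Omega$, the next estimate follows from the method of rotations. Theorem~\ref{gauss} gives it without any parity assumption, because it also controls the transpose of the linearized maximal operator.

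\begin{proposition}\label{strong}
Let $d\ge1$ and $1<p<\infty$, and let $\Omega\in L\log L(S^{d-1})$ have mean zero. Then
\[
 \|T_\Omega^*f\|_p\le Cp^*\|\Omega\|_{L\log L}\|f\|_p
\]
with an absolute constant $C$. In every dimension the order $p^*$ is optimal.
\end{proposition}

\begin{proof}
Let $\omega$ be as in Theorem~\ref{gauss}, and let $m:\R^d\to\{0,\dots,N\}$ be a Borel function. Put $A_k=\{m\le k\}$ and
\[
 \mathcal Lf(x)=\sum_{k=m(x)}^NT_k^\omega f(x)=\sum_{k=0}^N\one_{A_k}(x)\,T_k^\omega f(x).
\]
Proposition~\ref{mult} with $F_k=f$ and \eqref{symb} give $\|\mathcal L\|_{2\to2}\lesssim1$. The transpose of $\mathcal L$ is $f\mapsto\sum_kT_k^{\check\omega}(\one_{A_k}f)$, where $\check\omega(z)=\omega(-z)$. By Theorem~\ref{gauss}, both $\mathcal L$ and its transpose are of weak type $(1,1)$ with an absolute constant.

Marcinkiewicz interpolation bounds their $L^p$ norms by $C/(p-1)$ for $1<p\le3/2$, and the Riesz--Thorin theorem covers $3/2\le p\le2$. By duality, $\|\mathcal L\|_{p\to p}\lesssim p^*$ for all $1<p<\infty$. Since $m$ and $N$ are arbitrary, dilation and monotone convergence give $\|\mathcal S^\omega f\|_p\lesssim p^*\|f\|_p$. The last term in \eqref{pt2} obeys the same bound, by \eqref{class} and interpolation with $L^\infty$. The estimate now follows from \eqref{pt1} and \eqref{pt2}.

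For optimality, take the kernel of $R_1$. Its $L\log L$ norm is bounded uniformly in $d$, and $\|R_1\|_{p\to p}=\cot(\pi/(2p^*))$ by \cite{BW95,IM96}.
\end{proof}

\end{document}
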